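\documentclass[12pt,twoside]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\grad}{\nabla}
\renewcommand{\div}{\grad\cdot}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\yD}{\mathsf{D}}
\newcommand{\yS}{\mathsf{S}}
\newcommand{\yz}{\mathsf{z}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{supp}

\newtheorem{ex}{Example}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\begin{document}

\title{Weak solutions for compressible viscoplastic and shear-thinning fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct global weak solutions to the equations of compressible non-Newtonian flow on the two- and three-dimensional torus, for arbitrary data of finite energy. The viscous stress is a monotone, possibly multivalued and density-dependent function of the rate of strain that grows at most linearly. Bingham fluids and a range of shear-thinning power laws are included, provided that the adiabatic exponent exceeds an explicit threshold. In this regime the velocity is not an admissible test function. We exclude density oscillations by means of a logarithmic cost functional, and we identify the stress, also in the vacuum, by differentiating the energy at almost every time.
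\end{abstract}

\section{Introduction}

The density $\rho\ge0$ and the velocity $u$ of a barotropic viscous fluid obey
\begin{equation}\label{NS}
\left\{\begin{array}{rcl}
\partial_t\rho+\div(\rho u)&=&0,\\
\partial_t(\rho u)+\div(\rho u\otimes u)+\grad p(\rho)&=&\div S,
\end{array}\right.
\qquad S\in\cS(\rho,Du).
\end{equation}
Here $Du$ is the symmetric part of $\grad u$, and the constitutive law $\cS$ is set-valued if the fluid has a yield stress. We work in $Q=(0,T)\times\T^d$, where $\T^d$ is the unit torus and $d\in\{2,3\}$. For smooth solutions, multiplication of the momentum equation by $u$ gives
\begin{equation}\label{smooth}
\frac d{dt}\int e\,dx+\int S:Du\,dx=0,
\end{equation}
where
\[
e=\frac12\rho|u|^2+H(\rho),\qquad H(\lambda)=\lambda\int_1^\lambda\frac{p(z)}{z^2}\,dz .
\]
If $p\sim\rho^\gamma$ and $S:Du\sim|Du|^r$, this bounds $\rho$ in $L^\infty(L^\gamma)$ and $\grad u$ in $L^r(L^r)$. Neither bound prevents approximate solutions from oscillating, and both the pressure and the stress are nonlinear.

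For Newtonian fluids the stress is linear, and global weak solutions were constructed by Lions \cite{Lions} and by Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP}; see \cite{HPZ} for recent progress on the range of $\gamma$. These works exploit the fact that $\Delta^{-1}\div\div S$ is a multiple of $\div u$. Bresch and Jabin \cite{BJ} treat linear stresses with a small anisotropy.

For nonlinear stresses of polynomial growth, the existence of weak solutions in several dimensions is a long-standing problem. Mamontov \cite{Mamontov} assumes exponential growth of the stress. Feireisl, Liao and M\'alek \cite{FLM} assume $r\ge11/5$ and a singular bulk viscosity that keeps $\div u$ bounded; see also the note \cite{ZP}. For general laws, one has dissipative solutions, in which the equations or the constitutive relation hold only in a relaxed sense \cite{AFN,BLS}. Bingham fluids were treated in one dimension by Basov and Shelukhin \cite{BS}. Burtea and Szlenk \cite{BuS} solve the \emph{steady} problem for $r>3d/(d+2)$ and large $\gamma$, as well as a time-discretized Herschel--Bulkley model.

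In this paper we treat the evolution problem for $r\le 2$, which is the range of the usual viscoplastic and shear-thinning models. The classical way to identify a monotone stress is to compare the limit of \eqref{smooth} with the energy identity of the limit. For $d=3$ and $r<11/5$, however, such an identity is not available even if the fluid is incompressible. There one resorts to parabolic Lipschitz truncations \cite{DRW}, which rely on control of $\partial_tu$. In \eqref{NS} only $\partial_t(\rho u)$ is controlled, and $\rho$ may vanish on an arbitrary measurable set.

Our argument is modeled on Seis's stability theory for the continuity equation \cite{Seis}, which in turn builds on work of Crippa and De Lellis \cite{CDL}. Seis measures a defect by a bounded version of the cost $\log(z/\delta+1)$. The growth of the total cost is controlled by an integral norm of $\grad u$, uniformly in $\delta$, and the limit $\delta\to0$ shows that there is no defect. The defect that we consider is
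\[
E=\overline{H(\rho)}-H(\rho)\ge0,
\]
where the bar denotes the weak limit along approximate solutions. We will see that, formally and on each compact range of positive densities,
\[
\partial_tE+u\cdot\grad E\lesssim(1+|\grad u|^r)\,E .
\]
The rate is integrable and no better, so that Gronwall's lemma says nothing about $\int E\,dx$. Integrability is, however, all that is needed for the logarithmic cost
\[
\int\rho\,\log\left(\frac E\delta+1\right)dx .
\]

To derive the inequality for $E$, we borrow a second device from \cite[Lemma 1]{Seis}: a functional that is given by a supremum can be differentiated in time by freezing the maximizer. We apply it to the kinetic energy, whose maximizer is $u(t)$. At almost every single time this function is an admissible test function, although $u$ is not admissible in space-time. We thus compute the absolutely continuous part of the time derivative of the energy, and the singular part turns out to be irrelevant. This step requires a new estimate of the pressure in $L^1(L^{r'})$, where $r'=r/(r-1)$.

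Three further ideas come from earlier work. Energy balances were used to control density oscillations in \cite{FLM} and, for the anisotropic Stokes system, by Bresch and Burtea \cite{BB}. Identifying only the absolutely continuous part of the dissipation is the strategy of Zhikov \cite{Zhikov} for incompressible fluids. Defects that grow at an integrable rate along a Sobolev flow appear in the work of Lions and Masmoudi \cite{LM} on viscoelastic fluids.

We now state our assumptions. The pressure belongs to $C^1([0,\infty))\cap C^2((0,\infty))$ and satisfies
\begin{equation}\label{P}
p(0)=0,\qquad p'>0\mbox{ on }(0,\infty),\qquad C^{-1}\lambda^\gamma\le p(\lambda)\le C\lambda^\gamma\quad\mbox{for }\lambda\ge1 .
\end{equation}
For every $\lambda\ge0$ and every symmetric matrix $D$, the set $\cS(\lambda,D)$ is a nonempty convex set of symmetric matrices, and the graph of $\cS$ is closed. With $D^\circ$ the traceless part of $D$, we suppose that
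\begin{gather}
|S|\le C(1+|D|^{r-1}),\qquad S:D\ge C^{-1}|D^\circ|^r-C,\label{S1}\\
(S-S'):(D-D')\ge-C|\lambda-\lambda'|^2(1+|D'|^r)\label{S2}
\end{gather}
for all $S\in\cS(\lambda,D)$ and $S'\in\cS(\lambda',D')$. If $\cS$ does not depend on the density, \eqref{S2} just says that $\cS$ is monotone. The initial data satisfy
\begin{equation}\label{data}
0\le\rho_0\in L^\gamma,\quad\rho_0\not\equiv0,\quad m_0=0\mbox{ on }\{\rho_0=0\},\quad e_0:=\frac{|m_0|^2}{2\rho_0}+H(\rho_0)\in L^1 .
\end{equation}

\begin{definition}\label{D1}
A triple $(\rho,u,S)$ with $\rho\ge0$ and
\begin{gather*}
\rho\in C_w([0,T];L^\gamma),\qquad \rho u\in C_w([0,T];L^{\frac{2\gamma}{\gamma+1}}),\qquad\rho|u|^2\in L^\infty(L^1),\\
u\in L^r(W^{1,r}),\qquad S\in L^{r'}(Q)
\end{gather*}
is a weak solution of \eqref{NS} if both equations hold in the sense of distributions, $(\rho,\rho u)(0)=(\rho_0,m_0)$, $S\in\cS(\rho,Du)$ almost everywhere in $Q$, and
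\[
\int e(t)\,dx+\int_0^t\!\!\int S:Du\,dxd\tau\le\int e_0\,dx\qquad\mbox{for almost every }t .
\]
\end{definition}

\begin{theorem}[Existence]\label{T1}
Let $d\in\{2,3\}$, and let $r\in(1,2]$ and $\gamma>1$ satisfy
\begin{equation}\label{range}
\frac1\gamma+\frac2r+\frac2{r^2}<1+\frac2d .
\end{equation}
Assume \eqref{P}--\eqref{data}. Then, for every $T>0$, there exists a weak solution of \eqref{NS}. Its pressure belongs to $L^\sigma((0,T);L^{r'}(\T^d))$ for some $\sigma>1$.
\end{theorem}

For $r=2$, condition \eqref{range} reads $\gamma>2$ if $d=2$ and $\gamma>6$ if $d=3$. It thus admits the exponent $\gamma=7$ of Tait's equation of state for liquids. For large $\gamma$, it allows every $r>(1+\sqrt5)/2$ if $d=2$ and every $r>(3+\sqrt{39})/5\approx1.85$ if $d=3$. The stress need not be isotropic, strictly monotone, or derived from a potential.

\begin{ex}
Let $\mu$ and $\tau\ge0$ be bounded Lipschitz functions with $\inf\mu>0$, and let $\nu\ge0$. The Herschel--Bulkley law is
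\[
S=\mu(\rho)|D^\circ|^{r-2}D^\circ+\tau(\rho)Z+\nu|\tr D|^{r-2}(\tr D)I,
\]
where $Z=D^\circ/|D^\circ|$ if $D^\circ\ne0$, and $Z$ is any traceless symmetric matrix with $|Z|\le1$ otherwise. It describes a Bingham fluid if $r=2$ and a power-law fluid if $\tau=0$. To check \eqref{S2}, set $B=1+|D'|$, $z=|(D-D')^\circ|/B$ and $\eta=|\mu(\lambda)-\mu(\lambda')|+|\tau(\lambda)-\tau(\lambda')|$. Since $\eta$ is bounded,
\[
(S-S'):(D-D')\ge B^r\left(c(1+z)^{r-2}z^2-\eta z\right)\ge-C\eta^2B^r .
\]
\end{ex}

We do not expect \eqref{range} to be optimal. It is the condition under which the energy estimate places $\rho u\otimes u$ in $L^\sigma(L^{r'})$ for some $\sigma>1$, and for $\gamma=\infty$ it reduces to the restriction met in \cite{Zhikov}. Our method reaches neither the range $r>2d/(d+2)$ of the incompressible theory \cite{DRW} nor the range $\gamma>d/2$ of the Newtonian one. Still, Theorem \ref{T1} appears to be the first large-data existence result in several dimensions for unsteady compressible Bingham or shear-thinning flow in which both the pressure and the stress are identified.

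Section \ref{S:tools} collects the tools with which oscillations are measured. All proofs are given in Section \ref{S:proofs}.

\section{Young measures and logarithmic costs}\label{S:tools}

A bounded sequence $z_n$ in $L^1(Q;\R^N)$ has a subsequence that generates a \emph{Young measure}, that is, a family of probability measures on $\R^N$ indexed by $(t,x)\in Q$; see \cite{Ball}. We write $\la F\ra$ for the expectation of a Carath\'eodory function $F$. Suppose that $F_n-F(t,x,z_n)\to0$ in measure. Then $F_n\rightharpoonup\la F\ra$ in $L^1(Q)$ if the $F_n$ are equi-integrable, and
\begin{equation}\label{fatou}
\iint\la F\ra\,dxdt\le\liminf_{n\to\infty}\iint F_n\,dxdt
\end{equation}
if their negative parts are equi-integrable. A component of $z_n$ converges in measure precisely if its law is a Dirac mass almost everywhere.

The variable that corresponds to a sequence of densities will be called $\lambda$, and $\rho=\la\lambda\ra$. Because $\lambda H'=H+p$ and $H''=p'/\lambda>0$, the function
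\[
H(\lambda|\rho)=H(\lambda)-H(\rho)-H'(\rho)(\lambda-\rho)
\]
is positive for $\lambda\ne\rho>0$. The defect
\[
E=\la H\ra-H(\rho)=\la H(\lambda|\rho)\ra
\]
is the cost of transporting the law of $\lambda$ to the Dirac mass at its mean. Let $\rho$ vary in a compact subset of $(0,\infty)$. Then $H(\lambda|\rho)$ is comparable to $|\lambda-\rho|^2$ for $\lambda$ near $\rho$ and to $1+\lambda^\gamma$ elsewhere. If $\gamma\ge2$, it follows that
\begin{equation}\label{rel}
\la|\lambda-\rho|^2\ra+|\la p\ra-p(\rho)|\lesssim E .
\end{equation}

As in \cite{Seis}, we use a logarithmic cost that is bounded. For $0<\delta\le1/2$ let
\[
c_\delta(z)=\int_0^z\frac{(1-|s|)_+}{\delta+|s|}\,ds .
\]
This function is $C^1$ on $\R$, its derivative vanishes for $|z|\ge1$, and for $z\ge0$
\begin{equation}\label{cost}
0\le zc_\delta'(z)\le1,\qquad0\le\frac{c_\delta(z)}{|\log\delta|}\le2,\qquad\lim_{\delta\to0}\frac{c_\delta(z)}{|\log\delta|}=\mathbf 1_{z>0}.
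\end{equation}
Its evolution will be computed with the chain rule of DiPerna and Lions \cite[Section II]{DL}, in the following form. Let $u\in L^r(W^{1,r})$, and let $f\in L^{r'}(Q;\R^2)$ solve $\partial_tf+u\cdot\grad f=q\in L^1(Q)$ with initial value $f_0\in L^1$. Then $f\in C([0,T];L^1)$, and
\begin{equation}\label{chain}
\int F(f(t))\,dx=\int F(f_0)\,dx+\int_0^t\!\!\int\grad F(f)\cdot q+F(f)\div u\,dxd\tau
\end{equation}
for every bounded $F\in C^1(\R^2)$ with bounded gradient.

We need two more classical results. Let $M$ be the uncentered maximal operator in the time variable. The Fefferman--Stein inequality \cite{FS} states that, for $1<\sigma,k<\infty$,
\begin{equation}\label{FS}
\Big\|\Big(\sum_j(Mf_j)^k\Big)^{1/k}\Big\|_{L^\sigma}\lesssim\Big\|\Big(\sum_j|f_j|^k\Big)^{1/k}\Big\|_{L^\sigma}.
\end{equation}
Next, let $\Delta^{-1}$ be the inverse Laplacian on $\T^d$, extended by zero to the constants. By the div--curl lemma, cf.\ \cite[Lemma 3.4]{FNP}, the expression
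\begin{equation}\label{divcurl}
[f,m]:=f\,\grad\Delta^{-1}\div m-(\grad^2\Delta^{-1}f)\,m
\end{equation}
is weakly sequentially continuous from $L^{k_1}\times L^{k_2}$ to $L^k$ if $k_1,k_2<\infty$ and $1/k=1/k_1+1/k_2<1$.

\section{Proofs}\label{S:proofs}

We begin by fixing exponents. For $\theta=2-r$ and $1/\ell=1/r-1/d$, condition \eqref{range} is equivalent to
\begin{equation}\label{expo}
\frac1a+\frac1\ell<\frac1{r'},\qquad\mbox{where}\quad\frac1a:=\frac{2-\theta}{2\gamma}+\frac\theta2+\frac{1-\theta}\ell .
\end{equation}
We may therefore choose $\theta\in(2-r,1)$ and $\ell<\infty$ with $1/\ell>1/r-1/d$ such that \eqref{expo} holds. The embeddings $W^{1,r}\subset L^\ell$ and $L^{\ell'}\subset W^{-1,r'}$ are then compact. The expression for $1/a$ is affine in $\theta$ and exceeds $1/2\ge1/r'$ at $\theta=1$, so it is increasing in $\theta$. Consequently,
\begin{equation}\label{expo2}
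\frac1\gamma+\frac2\ell<\frac1{r'}\le\frac12,\qquad\frac1a<\frac1d-\frac{2-r}r,\qquad\sigma:=\frac r{2-\theta}>1 .
\end{equation}
In particular $\gamma>r'\ge2$, $\ell>r$ and $a>d$. We also fix $\beta\in C_c^\infty((-1,1))$ with $\beta\ge0$ and $\sum_{j\in\Z}\beta(\cdot-j)^2=1$, and we set
\[
\beta_j(\lambda)=\beta(\log\lambda-j),\qquad P_j=\exp(\gamma j).
\]

Our approximation depends on two parameters $\eps,\kappa\in[0,1]$. Let $J_\eps$ be the convolution in $x$ with an even standard mollifier, and let $J_0$ be the identity. With
\[
m=\rho u,\qquad v=J_\eps u,\qquad g=g(\rho)=\kappa\rho^{\gamma(r'-1)},
\]
we consider
\begin{equation}\label{app}
\left\{\begin{array}{rcl}
\partial_t\rho+\div(\rho v)&=&-g\rho,\\
\partial_tm+\div(m\otimes v)+\grad J_\eps p(\rho)&=&\div S-gm .
\end{array}\right.
\end{equation}
For $\eps=0$ we keep the data $(\rho_0,m_0)$ and the law $S\in\cS(\rho,Du)$. For $\eps>0$ the initial density is $\rho_0^\eps=J_\eps\rho_0+\eps$, and the initial velocity is a trigonometric polynomial $u_0^\eps$ with $\|\sqrt{\rho_0^\eps}u_0^\eps-m_0/\sqrt{\rho_0}\|_{L^2}\le\eps$. Moreover $S=S_\eps(\rho,Du)$, where $S_\eps$ is obtained by mollifying the element of least norm of $\cS(\lambda,D)$ at scale $\eps$ in both variables (one-sidedly in $\lambda$). The function $S_\eps$ is smooth and monotone in $D$, and
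\begin{equation}\label{Seps}
|S_\eps|\lesssim1+|D|^{r-1},\qquad S_\eps:D\ge c|D^\circ|^r-C(1+|D|^{r-1}).
\end{equation}
Since $\cS$ has convex values and a closed graph, every limit point of the graphs of $S_\eps$ as $\eps\to0$ lies in the graph of $\cS$.

We call $b\in C([0,\infty))\cap C^1((0,\infty))$ \emph{admissible} if $b$ is constant for large $\lambda$ and $\lambda b'(\lambda)\to0$ as $\lambda\to0$. An \emph{$(\eps,\kappa)$-solution} is a distributional solution of the problem just described that has the regularity of Definition \ref{D1} and the following properties. First, for admissible $b$,
\begin{equation}\label{ren}
\partial_tb(\rho)+\div(b(\rho)v)=b(\rho)\div v-\rho b'(\rho)(\div v+g),
\end{equation}
with initial value $b(\rho(0))$. Second, for almost every $t$,
\begin{equation}\label{en}
\int e(t)\,dx+\int_0^t\!\!\int S:Du+g(e+p)\,dxd\tau\le\int e(0)\,dx .
\end{equation}
Third, and only if $\eps>0$, for every $\varphi\in C_c^\infty([0,T)\times\T^d)$,
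\begin{multline}\label{locen}
\iint\varphi\,(S:Du+g(e+p))\,dxdt=\int\varphi(0)e(0)\,dx\\
+\iint e\,\partial_t\varphi+(ev-Su)\cdot\grad\varphi+p\,\big(\div J_\eps(\varphi u)-\varphi\div v\big)\,dxdt .
\end{multline}
A $(0,0)$-solution is a weak solution of \eqref{NS}. Unless stated otherwise, constants do not depend on $\eps$ and $\kappa$.

Theorem \ref{T1} rests on the following compactness statement, in which $\kappa_0$ is the constant of Lemma \ref{L1} below. We denote by $(\lambda,\yD,\yS,\yz)$ the variables of the Young measure generated by $(\rho_n,Du_n,S_n,\div v_n)$, and we abbreviate $p_n=p(\rho_n)$, $\bar p=\la p\ra$ and $\bar S=\la\yS\ra$.

\begin{prop}\label{P1}
Let $(\rho_n,u_n,S_n)$ be $(\eps_n,\kappa_n)$-solutions with $0<\eps_n\to0$ and $\kappa_0\ge\kappa_n\to\kappa$ that generate a Young measure. Suppose that
\begin{gather}
p_n\mbox{ and }p_nv_n\mbox{ are equi-integrable},\qquad\eps_n\|p_n\|_{L^{r'}(Q)}\to0,\label{HA}\\
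\bar p\in L^1(L^{r'}),\qquad\la|p-\bar p|^{r'}\ra\in L^1(Q).\label{HB}
\end{gather}
Then a subsequence converges weakly to a $(0,\kappa)$-solution $(\rho,u,\bar S)$, and $\rho_n\to\rho$, $p_n\to p(\rho)$ and $p_nv_n\to p(\rho)u$ strongly in $L^1(Q)$.
\end{prop}

We prove it in a series of lemmas. The first one provides the approximate solutions and their basic bounds.

\begin{lemma}\label{L1}
There is $\kappa_0>0$ with the following properties. For every $(\eps,\kappa)$-solution with $\kappa\le\kappa_0$, the function $U(t)=1+\|u(t)\|_{W^{1,r}}+\|g(t)\|_{L^r}$ satisfies
\begin{gather}
\|\rho^\gamma+\rho|u|^2\|_{L^\infty(L^1)}+\kappa\|p\|_{L^{r'}(Q)}^{r'}+\|U\|_{L^r}\lesssim1,\qquad\|g\|_{L^r(Q)}\lesssim\kappa^{1/r'},\label{b1}\\
\|m\|_{L^a}+\|\sqrt\rho u\|_{L^a}\lesssim U^{1-\theta},\qquad\|S\|_{L^{r'}}+\|m\otimes v\|_{L^{r'}}+\|gm\|_{L^{\ell'}}\lesssim U^{2-\theta}.\label{b2}
\end{gather}
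If $\eps>0$ and $\kappa\le\kappa_0$, an $(\eps,\kappa)$-solution exists.
\end{lemma}

\begin{proof}
The operator $\div(Du)^\circ=\frac12\Delta u+(\frac12-\frac1d)\grad\div u$ is elliptic, so that $\|\grad u\|_{L^r}\lesssim\|(Du)^\circ\|_{L^r}$ on the torus. Moreover $g(H+p)\ge c\kappa\rho^{\gamma r'}-C$ and $g^r=\kappa^r\rho^{\gamma r'}$. Hence \eqref{en}, \eqref{S1} and \eqref{Seps} give \eqref{b1}, except for the bound on the mean of $u$. The total loss of mass is $\iint g\rho\lesssim\kappa^{1/r'}$. For small $\kappa_0$ the mass thus stays above $\frac12\int\rho_0$, and then $\|u\|_{L^r}\lesssim\|\grad u\|_{L^r}+|\int\rho u|$. This proves \eqref{b1}. H\"older's inequality applied to
\[
\rho|u|=\rho^{1-\theta/2}(\sqrt\rho|u|)^\theta|u|^{1-\theta},\qquad\sqrt\rho|u|=\rho^{(1-\theta)/2}(\sqrt\rho|u|)^\theta|u|^{1-\theta}
\]
gives the first part of \eqref{b2}, and the second part follows from \eqref{expo}.

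For $\eps>0$ we use Galerkin's method, as in \cite{FNP}. The velocity $u_N$ is a trigonometric polynomial of degree $N$, the momentum equation is projected accordingly, and the equation for $\rho_N$ is solved along the characteristics of $v_N=J_\eps u_N$. Since $u_N$ is a test function, \eqref{en} holds with equality. The local solution therefore extends to $[0,T]$ and obeys \eqref{b1}. In the rest of this proof, constants depend on $\eps$. As $v_N$ is bounded in $L^r(C^2)$, the densities are bounded from above and away from zero, and they are Lipschitz in $x$. Then $u_N$ is bounded in $L^\infty(L^2)$, and $\rho_N$ is Lipschitz on $Q$, uniformly in $N$. Along a subsequence, $\rho_N\to\rho$ uniformly, $u_N\to u$ in $C_w([0,T];L^2)$, $v_N\to v$ in $C([0,T];C^1)$ and $S_N\rightharpoonup S$ in $L^{r'}(Q)$. The limit solves \eqref{app} and \eqref{ren}.

Condition \eqref{range} implies $r(d+2)/d\ge r'$, so that $u\in L^{r'}(Q)$ by interpolation. Because $\rho$ is Lipschitz and positive, $\partial_tu\in L^{r'}(W^{-1,r'})$. We may thus test with $u$ and with $\varphi u$, which gives \eqref{en} with equality for every $t$, and \eqref{locen}. Comparing the energy identities at time $T$ and using weak lower semicontinuity, we find $\limsup\iint S_N:Du_N\le\iint S:Du$. Minty's argument yields $S=S_\eps(\rho,Du)$.
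\end{proof}

We next determine the equations for weak limits. Inside brackets, $g$ stands for $\kappa\lambda^{\gamma(r'-1)}$, and we set $\Gamma=\la\lambda g\ra\ge0$.

\begin{lemma}\label{L2}
Consider $(\eps_n,\kappa_n)$-solutions with $0\le\eps_n\to0$ and $\kappa_0\ge\kappa_n\to\kappa$ whose pressures are equi-integrable. Along a subsequence, $u_n,v_n\rightharpoonup u$ in $L^r(W^{1,r})$, $\rho_n\to\rho$ in $C_w([0,T];L^\gamma)$ and $m_n\to m=\rho u$ in $C_w([0,T];L^{2\gamma/(\gamma+1)})$. Moreover,
\begin{equation}\label{strongu}
\iint(\rho+\rho_n)|u_n-u|^r\,dxdt\to0,
\end{equation}
and for admissible $b$,
\begin{gather}
\partial_t\rho+\div m=-\Gamma,\qquad\partial_tm+\div(m\otimes u)+\grad\bar p=\div\bar S-\Gamma u,\label{lim}\\
\partial_t\la b\ra+\div(\la b\ra u)=\la b\,\yz-\lambda b'(\yz+g)\ra,\label{limb}
\end{gather}
with initial values $\rho_0$, $m_0$ and $b(\rho_0)$.
\end{lemma}

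\begin{proof}
By \eqref{app} and Lemma \ref{L1}, $\rho_n$ and $m_n$ are weakly equicontinuous in time. Because $L^{2\gamma/(\gamma+1)}\subset L^{\ell'}$, both converge in $C([0,T];W^{-1,r'})$. It follows that $m=\rho u$ and that
\[
\iint\rho_n|u_n-\psi|^2\,dxdt\to\iint\rho|u-\psi|^2\,dxdt
\]
for smooth $\psi$. By \eqref{expo2} we have $r\gamma'<\ell$, so $w\mapsto|w|^r$ maps bounded subsets of $W^{1,r}$ to precompact subsets of $L^{\gamma'}$. Therefore
\[
\Big|\int(\rho_n-\rho)|w|^r\,dx\Big|\le o(1)\|w\|_{W^{1,r}}^r
\]
uniformly in $t$ and $w$. With $w=u_n-\psi$ and H\"older's inequality, we obtain
\[
\limsup_{n\to\infty}\iint\rho|u_n-\psi|^r\,dxdt\lesssim\Big(\iint\rho|u-\psi|^2\,dxdt\Big)^{r/2}.
\]
We let $\psi\to u$ in $L^2(\rho\,dxdt)$ and then take $w=u_n-u$ to arrive at \eqref{strongu}.

Since also $v_n-u_n\to0$ in $L^r(Q)$, we infer that
\begin{equation}\label{subst}
F(\rho_n,u_n,v_n)-F(\rho_n,u,u)\to0\quad\mbox{in measure}
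\end{equation}
for every continuous $F$ that vanishes when its first argument does. All terms in \eqref{app} and \eqref{ren} are equi-integrable, and we may assume that $b(0)=0$. This gives \eqref{lim} and \eqref{limb}.
\end{proof}

From here to the proof of Proposition \ref{P1}, its hypotheses are in force. Let $\varphi=\zeta^2$ with $\zeta\in C^\infty(\T^d)$, and let
\[
K(t)=\frac12\int\varphi\rho|u|^2\,dx,\qquad I(t)=\int\varphi\la H\ra\,dx .
\]
For a function $f$ of time, $d^+f(t)$ denotes the essential lower limit of $(f(t+h)-f(t))/h$ as $h\downarrow0$. We estimate $d^+K$ by freezing the maximizer.

\begin{lemma}\label{L3}
For almost every $t$,
\[
d^+K\ge\int\frac12\rho|u|^2u\cdot\grad\varphi-\bar S:\grad(\varphi u)+\bar p\,\div(\varphi u)-\frac12\varphi\Gamma|u|^2\,dx .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{L1}, \eqref{expo2} and \eqref{HB}, the following functions are Bochner integrable in time: $m\otimes u$, $\bar S$ and $\bar p$ with values in $L^{r'}$, $\Gamma u$ with values in $L^{\ell'}$, $m$ with values in $L^a$, and $\Gamma$ with values in $L^{(\ell/2)'}$. Let $t$ be a common Lebesgue point at which $\psi:=u(t)\in W^{1,r}$ and $m(t)=\rho(t)\psi$. For almost every $\tau$,
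\[
K(\tau)\ge L(\tau):=\int\varphi\Big(m(\tau)\cdot\psi-\frac12\rho(\tau)|\psi|^2\Big)dx,
\]
and equality holds at $\tau=t$. In view of \eqref{expo} and \eqref{expo2}, the time-independent functions $\varphi\psi$ and $\varphi|\psi|^2$ may be used in \eqref{lim}, by approximation of $\psi$ in $W^{1,r}$. Hence $L$ is absolutely continuous with
\begin{multline*}
L'=\int(m\otimes u-\bar S):\grad(\varphi\psi)+\bar p\,\div(\varphi\psi)-\varphi\Gamma u\cdot\psi\,dx\\
-\frac12\int m\cdot\grad(\varphi|\psi|^2)-\varphi\Gamma|\psi|^2\,dx .
\end{multline*}
By the choice of $t$, the function $L$ is differentiable at $t$ and this formula holds there. Thus $d^+K(t)\ge L'(t)$, and it remains to insert $\psi=u(t)$.
\end{proof}

For the internal energy, the difficulty is that $\la p\yz\ra$ need not be integrable on $Q$. Convexity allows us to evaluate the pressure at the frozen time only.

\begin{lemma}\label{L4}
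For almost every $t$,
\[
d^+I\ge\int\la H\ra u\cdot\grad\varphi-\varphi\la p\,\yz+g(H+p)\ra\,dx .
\]
\end{lemma}

\begin{proof}
By \eqref{fatou}, the function $G=(\int\la(|\yz|+g+|u|)^r\ra\,dx)^{1/r}$ belongs to $L^r(0,T)$. We define $G_j$ in the same way, with the factor $\mathbf 1_{\spt\beta_j}(\lambda)$ inserted in the bracket. Then $\sum_jG_j^r\le2G^r$. For $j\ge2$ let
\[
I_j=\int\varphi\la H\beta_j^2\ra\,dx .
\]
On $\spt\beta_j$ we have $H\sim p\sim P_j$ and $|\lambda(H\beta_j^2)'|\lesssim P_j\beta_j$. Moreover $(|\zeta|\beta_j)^{r'}\lesssim\varphi\beta_j^2$, because $r'\ge2$. It follows from \eqref{limb} that $I_j$ has an absolutely continuous representative with
\[
|I_j'|\lesssim P_j\int|\zeta|\la\beta_j(|\yz|+g+|u|)\ra\,dx\lesssim P_j^{1/r}I_j^{1/r'}G_j .
\]
Thus $|(I_j^{1/r})'|\lesssim P_j^{1/r}G_j$, and the convexity of $s\mapsto s^r$ gives
\[
I_j(t+h)-I_j(t)\ge-CI_j(t)^{1/r'}P_j^{1/r}\int_t^{t+h}G_j\,d\tau .
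\]
We sum over $j>N\ge1$ and apply H\"older's inequality in $j$. At Lebesgue points $t$ of $G$,
\[
d^+\sum_{j>N}I_j\ge-C\,G(t)\Big(\int\la p^{r'}\mathbf 1_{\log\lambda>N}\ra(t,x)\,dx\Big)^{1/r'}.
\]
By \eqref{HB}, $\int\la p^{r'}\ra\,dx$ is finite for almost every $t$, and then the right-hand side tends to zero as $N\to\infty$.

The remaining part $H_N=H\sum_{j\le N}\beta_j^2$ is admissible, so that $\int\varphi\la H_N\ra\,dx$ is differentiable almost everywhere, with derivative given by \eqref{limb}. Since $|H_N|+|\lambda H_N'|\lesssim1+p$, dominated convergence at fixed $t$ shows that this derivative tends to the asserted expression.
\end{proof}

We now compare these two bounds with the limit of the energy balance. The quantities of interest are the defect of the dissipation and the defect of the pressure work,
\[
\mathcal D=\la\yS:\yD\ra-\bar S:Du,\qquad\mathcal W=\la(p-\bar p)\yz\ra=\la p\,\yz\ra-\bar p\,\div u .
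\]
Both belong to $L^1(Q)$, by \eqref{fatou} and \eqref{HB}.

\begin{lemma}\label{L5}
We have $\mathcal D\le\mathcal W$ almost everywhere in $\{\rho>0\}$. Moreover, $\int\mathcal D\,dx\le\int\mathcal W\,dx$ for almost every $t$.
\end{lemma}

\begin{proof}
We pass to the limit in \eqref{locen} for a nonnegative test function $\phi$. The factor of $p_n$ in the last term differs from $v_n\cdot\grad\phi$ by $O(\eps_n)$ in $L^r(Q)$, and this error is negligible by \eqref{HA}. Because $1/2+1/a+1/\ell<1$, the sequence $\rho_n|u_n|^2(1+|v_n|)$ is bounded in $L^\sigma(L^k)$ for some $k>1$. Together with \eqref{HA}, this shows that $e_n$ and $(e_n+p_n)v_n$ are equi-integrable. Their limits are identified by \eqref{subst}. On the left-hand side we use \eqref{Seps} and \eqref{fatou}. After passing to a subsequence,
\[
S_n(u_n-u)\rightharpoonup Y,\qquad|S_n|^{r'}+|\grad(u_n-u)|^r\rightharpoonup\omega
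\]
as measures on $[0,T]\times\T^d$. With $\bar e=\frac12\rho|u|^2+\la H\ra$, we obtain
\begin{multline}\label{limen}
\iint\phi\Big(\la\yS:\yD\ra+\frac12\Gamma|u|^2+\la g(H+p)\ra\Big)dxdt\le\int\phi(0)e_0\,dx\\
+\iint\bar e\,\partial_t\phi+\big((\bar e+\bar p)u-\bar Su\big)\cdot\grad\phi\,dxdt-\int\grad\phi\cdot dY .
\end{multline}

We take for $\phi$ the product of $\varphi=\zeta^2$ and a function of time. Then \eqref{limen} bounds the distributional derivative of $K+I$ from above by a measure. Hence $K+I$ agrees almost everywhere with a function of locally bounded variation. The pointwise derivative of that function is the density of the absolutely continuous part of $(K+I)'$, and it is at least $d^+K+d^+I$. Let $y_\varphi(t)$ be the density of the absolutely continuous part of the time marginal of $\grad\varphi\cdot Y$. When we insert Lemmas \ref{L3} and \ref{L4}, all other fluxes and all damping terms cancel, and there remains
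\begin{equation}\label{slice}
\int\varphi\,(\mathcal D-\mathcal W)\,dx\le-y_\varphi(t)\qquad\mbox{for almost every }t .
\end{equation}
The choice $\varphi=1$ proves the second assertion.

For the first one we must show that $Y$ does not contribute outside of the vacuum. Let $B$ be a small ball of radius $R$, and choose $\varphi$ with $\mathbf 1_{B/2}\le\varphi\le\mathbf 1_B$ and $|\grad\varphi|\lesssim1/R$. Let $\eta,\vartheta>0$. Since $\rho\in C([0,T];L^1)$, see Section \ref{S:tools}, the set
\[
O=\big\{t\in(0,T):\ |B\cap\{\rho(t)\le\eta\}|<\vartheta|B|\big\}
\]
is open. For $t\in O$ and $w\in W^{1,r}$, the inequalities of H\"older and Sobolev give
\[
\|w\|_{L^r(B)}\le\|w\mathbf 1_{\rho>\eta}\|_{L^r}+C\vartheta^{\frac1r-\frac1\ell}\big(\|w\|_{L^r(B)}+R\|\grad w\|_{L^r(B)}\big).
\]
For small $\vartheta$ we absorb $\|w\|_{L^r(B)}$. With $w=u_n-u$, this yields
\begin{multline*}
\Big|\int S_n(u_n-u)\cdot\grad\varphi\,dx\Big|\lesssim\vartheta^{\frac1r-\frac1\ell}\int_B|S_n|^{r'}+|\grad(u_n-u)|^r\,dx\\
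+\frac1R\|S_n\|_{L^{r'}}\|(u_n-u)\mathbf 1_{\rho>\eta}\|_{L^r}.
\end{multline*}
The last term tends to zero in $L^1(0,T)$, by \eqref{strongu}. We write $\omega=\omega_t\otimes dt+\omega^s$, where the time marginal of $\omega^s$ is singular. Because $O$ is open, we may pass to the limit and find
\begin{equation}\label{ybound}
|y_\varphi(t)|\lesssim\vartheta^{\frac1r-\frac1\ell}\,\omega_t(\overline B)\qquad\mbox{for almost every }t\in O .
\end{equation}

Outside of one null set of times, \eqref{slice} and \eqref{ybound} hold for all rational $\eta$ and $\vartheta$ and all balls with rational center and radius. Fix such a time. Almost every $x$ with $\rho(t,x)>\eta$ is a density point of $\{\rho(t)>\eta\}$ and a Lebesgue point of $(\mathcal D-\mathcal W)(t)$, and $\omega_t$ has finite upper density at $x$. Along rational balls that contain $x$ and shrink to it, we eventually have $t\in O$. Dividing \eqref{slice} by $\int\varphi\,dx$, we get $(\mathcal D-\mathcal W)(t,x)\le C(t,x)\vartheta^{1/r-1/\ell}$. It remains to let $\vartheta\to0$.
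\end{proof}

We can now estimate the logarithmic cost.

\begin{lemma}\label{L6}
The densities $\rho_n$ converge to $\rho$ in measure.
\end{lemma}

\begin{proof}
We fix $\chi\in C_c^1((0,\infty))$ with $\chi\ge0$ and first claim that, for almost every $t$,
\begin{equation}\label{logid}
\int\chi(\rho)c_\delta(E)\,dx\Big|_t=\int_0^t\!\!\int c_\delta(E)\big((\chi-\rho\chi')\div u-\chi'\Gamma\big)+\chi c_\delta'(E)\,\mathcal N\,dxd\tau,
\end{equation}
where $\chi$ and $\chi'$ are evaluated at $\rho$, and
\[
\mathcal N=-\big(E+\bar p-p(\rho)\big)\div u-\mathcal W-\big\la\lambda g\,(H'(\lambda)-H'(\rho))\big\ra .
\]
Let $\Theta$ be smooth and nondecreasing, equal to the identity on $(-\infty,1]$ and constant on $[2,\infty)$. The function $b_k=k\Theta(H/k)$ is admissible. By \eqref{lim} and \eqref{limb},
\begin{align*}
(\partial_t+u\cdot\grad)\rho&=-\rho\,\div u-\Gamma,\\
(\partial_t+u\cdot\grad)\la b_k\ra&=\la b_k(\yz-\div u)-\lambda b_k'(\yz+g)\ra=:q_k .
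\end{align*}
We apply \eqref{chain} to the pair $(\rho,\la b_k\ra)$ and to $F(\rho,s)=\chi(\rho)c_\delta(s-H(\rho))$. The initial term vanishes for large $k$. Wherever $\partial_sF\ne0$, we have $\la b_k\ra\lesssim1$ and thus $\la\min\{p,k\}\ra\lesssim1$. There, as truncation is $1$-Lipschitz,
\[
\la\min\{p,k\}^{r'}\ra^{1/r'}\lesssim1+\la|p-\bar p|^{r'}\ra^{1/r'}.
\]
Since $|b_k|+|\lambda b_k'|\lesssim1+\min\{p,k\}$, it follows that, for fixed $\delta$ and $\chi$,
\[
|\partial_sF\,q_k|\lesssim\big(1+\la|p-\bar p|^{r'}\ra^{1/r'}\big)\la(|\yz|+g)^r\ra^{1/r}.
\]
This bound is integrable by \eqref{HB}. Almost everywhere, $\la b_k\ra\to\la H\ra$ and
\[
q_k\to-\la H+p\ra\div u-\mathcal W-\la\lambda gH'\ra .
\]
Dominated convergence gives \eqref{logid}.

We estimate $\mathcal N$ at points where $\rho\in\spt\chi$. For any $S'\in\cS(\rho,Du)$, we have $\mathcal D=\la(\yS-S'):(\yD-Du)\ra$. The Young measure is carried by the graph of $\cS$. Lemma \ref{L5}, \eqref{S2} and \eqref{rel} therefore give
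\[
-\mathcal W\le-\mathcal D\lesssim(1+|Du|^r)\la|\lambda-\rho|^2\ra\lesssim(1+|Du|^r)E .
\]
The function $f(\lambda)=\lambda g(\lambda)(H'(\lambda)-H'(\rho))$ is $C^2$ on $(0,\infty)$, is bounded from below, and vanishes at $\rho$. Hence $-f(\lambda)+f'(\rho)(\lambda-\rho)\lesssim H(\lambda|\rho)$, and so $-\la f\ra\lesssim E$. Using \eqref{rel} once more, we obtain
\[
\mathcal N\lesssim(1+|\grad u|^r)E .
\]
By \eqref{cost}, the last term in \eqref{logid} is thus at most $C_\chi\iint1+|\grad u|^r\,dxdt$, \emph{uniformly in} $\delta$.

We divide \eqref{logid} by $|\log\delta|$ and let $\delta\to0$:
\[
\int\chi(\rho)\mathbf 1_{E>0}\,dx\Big|_t\le\int_0^t\!\!\int\mathbf 1_{E>0}\big((\chi-\rho\chi')\div u-\chi'\Gamma\big)\,dxd\tau .
\]
Finally, we choose $\chi_k$ with $\chi_k(\rho)=\rho$ on $[1/k,k]$ and $|\chi_k'|\lesssim1$. Because $\rho\,\div u$ and $\Gamma\ge0$ are integrable, the limit $k\to\infty$ gives $\int\rho\mathbf 1_{E>0}\,dx=0$. The law of $\lambda$ is therefore a Dirac mass where $\rho>0$. The same is true where $\rho=0$, since $\lambda\ge0$.
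\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
The strong convergences follow from Lemma \ref{L6}, \eqref{subst} and \eqref{HA}. In particular, $\mathcal W=0$. As $\lambda=\rho$ almost surely, \eqref{S2} gives $\mathcal D\ge0$. The second part of Lemma \ref{L5} now shows that $\mathcal D=0$ almost everywhere in $Q$, including the vacuum. At almost every point, and for all $D'$ and $S'\in\cS(\rho,D')$, we thus have
\[
(\bar S-S'):(Du-D')=\la(\yS-S'):(\yD-D')\ra\ge0 .
\]
We take $D'=Du+sZ$ and let $s\downarrow0$. For every symmetric $Z$, this produces some $S''\in\cS(\rho,Du)$ with $\bar S:Z\le S'':Z$. Since $\cS(\rho,Du)$ is closed and convex, it contains $\bar S$. Equations \eqref{lim} and \eqref{limb} reduce to \eqref{app} and \eqref{ren} with $\eps=0$. Inequality \eqref{en} follows from \eqref{limen} with $\phi$ independent of $x$.
\end{proof}

For fixed $\kappa>0$, the hypotheses of the proposition will follow from \eqref{b1}. To remove the damping, we need two estimates of the pressure that are uniform in $\kappa$. In the first one, each level of the density is followed over its own time interval, which is so short that the size of the level set hardly changes.

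\begin{lemma}\label{L7}
Every $(0,\kappa)$-solution with $0<\kappa\le\kappa_0$ satisfies $\|p(\rho)\|_{L^\sigma(L^{r'})}\lesssim1$.
\end{lemma}

\begin{proof}
Let $\Phi=\Delta^{-1}\div m$ and $\cR=\Delta^{-1}\div\div$. The momentum equation gives
\begin{equation}\label{Phi}
\partial_t\Phi=\Sigma-p,\qquad\Sigma:=\int p\,dx+\cR(S-m\otimes u)-\Delta^{-1}\div(gm).
\end{equation}
By \eqref{b2}, $\|\grad\Phi\|_{L^a}\lesssim U^{1-\theta}$ and $\|\Sigma\|_{L^{r'}}\lesssim U^{2-\theta}$. We extend functions of time by zero and set
\[
W=\|p\|_{L^{r'}}+\|\Sigma\|_{L^{r'}},\qquad X=M(U^{2-\theta}),\qquad V=X^{\frac1{2-\theta}}\ge1 .
\]
Then $\|X\|_{L^\sigma}\lesssim1$, and $\|W\|_{L^\sigma}$ is finite because $\kappa>0$. By Jensen's inequality, the average of $U^k$ over any interval with endpoint $t$ is at most $V(t)^k$ if $0\le k\le2-\theta$. For $j\ge1$ let
\[
\xi_j=\Big(\int\beta_j(\rho)^2\,dx\Big)^{1/r},\qquad s_j=\Big(\int\beta_j(\rho)^2|\Sigma|^{r'}\,dx\Big)^{1/r'}.
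\]
Let $q_j$ be the right-hand side of \eqref{ren} for $b=\beta_j^2$. As $|q_j|\lesssim\beta_j(\rho)(|\div u|+g)$ and $\beta_j^{r'}\le\beta_j^2$, we have $\|q_j\|_{L^1}\lesssim\xi_j^{r-1}U$. Hence $\xi_j$ is absolutely continuous with $|\xi_j'|\lesssim U$.

Fix $j$ and a time $t$ at which \eqref{b2} holds, $U(t)\le V(t)<\infty$, $MW(t)<\infty$ and $\xi:=\xi_j(t)>0$. In what follows, $V$, $X$ and all maximal functions are evaluated at $t$. Let
\[
h=c\,\xi/V .
\]
If the constant $c$ is small, then $h\le T/2$, and there is an interval $A\subset[0,T]$ of length $h$ with endpoint $t$ on which $\xi/2\le\xi_j\le2\xi$. For $\tau\in A$, let $\Psi(\tau)=\Phi(\tau)-\Phi(t)$. Then
\[
\|\Psi(\tau)\|_{L^{r'}}\le h\,MW,\qquad\|\grad\Psi(\tau)\|_{L^a}\lesssim(U(\tau)+V)^{1-\theta}.
\]
Since $\Psi$ has mean zero and $a>d$, the Gagliardo--Nirenberg inequality yields
\begin{equation}\label{GN}
\|\Psi(\tau)\|_{L^\infty}\lesssim(h\,MW)^\alpha(U(\tau)+V)^{(1-\theta)(1-\alpha)},\qquad\frac\alpha{1-\alpha}=r'\Big(\frac1d-\frac1a\Big).
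\end{equation}
By \eqref{expo2}, $\alpha/(1-\alpha)>(2-r)/(r-1)$, that is, $\alpha>2-r$.

After mollification, $\Psi$ can serve as a test function in \eqref{ren}. With \eqref{Phi}, we find
\[
\frac d{d\tau}\int\beta_j^2\Psi\,dx=\int\beta_j^2(\Sigma-p)+\beta_j^2u\cdot\grad\Psi+q_j\Psi\,dx .
\]
We multiply by $1-|\tau-t|/h$ and average over $A$. There are no boundary terms, because $\Psi(t)=0$. As $p\sim P_j$ on $\spt\beta_j$, it follows that
\[
P_j\xi^r\lesssim\frac1h\int_A\Big[\int\beta_j^2|\Sigma|+\beta_j^2|u||\grad\Psi|\,dx+\|\Psi\|_{L^\infty}\Big(\xi^{r-1}U+\frac{\xi^r}h\Big)\Big]d\tau .
\]
By H\"older's inequality, the first term contributes at most $C\xi\,Ms_j$. The second one contributes at most $C\xi^{1+\eta}X$, where $\eta=r(1-1/a-1/\ell)-1$ is positive by \eqref{expo}. By \eqref{GN} and the choice of $h$, the last term contributes at most
\[
C\xi^{r-1}\Big(\frac{\xi\,MW}V\Big)^\alpha V^{(1-\theta)(1-\alpha)+1}=C\xi^{r-1+\alpha}(MW)^\alpha X^{1-\alpha}.
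\]
Dividing by $\xi$, we obtain for almost every $t$
\[
P_j\xi_j^{r-1}\lesssim Ms_j+\xi_j^\eta X+\xi_j^{\alpha+r-2}(MW)^\alpha X^{1-\alpha},
\]
which is trivially true if $\xi_j(t)=0$.

The energy bound gives $\xi_j^r\lesssim1/P_j$, so that the last two terms are summable in $j$. Since $\|p\|_{L^{r'}}^{r'}\lesssim1+\sum_{j\ge1}(P_j\xi_j^{r-1})^{r'}$, we conclude that
\[
W\lesssim\Big(\sum_{j\ge1}(Ms_j)^{r'}\Big)^{1/r'}+X+(MW)^\alpha X^{1-\alpha}.
\]
We take $L^\sigma$ norms and use \eqref{FS} together with $\sum_js_j^{r'}\le\|\Sigma\|_{L^{r'}}^{r'}$. The result is $\|W\|_{L^\sigma}\lesssim1+\|W\|_{L^\sigma}^\alpha$, which proves the lemma because $\alpha<1$.
\end{proof}

The second estimate is a variant of the bound on the oscillation defect measure in \cite{FNP}. It rests on the weak continuity argument of Lions \cite{Lions}, which does not use the form of the stress.

\begin{lemma}\label{L8}
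If a sequence of $(0,\kappa_n)$-solutions with $0<\kappa_n\to0$ generates a Young measure, then $\la|p-\bar p|^{r'}\ra\in L^1(Q)$.
\end{lemma}

\begin{proof}
By Lemma \ref{L7}, Lemma \ref{L2} applies, and $\Gamma=0$. Let $b\in C_c^1([0,\infty))$ and $\phi\in C_c^\infty(Q)$. We write $b_n=b(\rho_n)$, and $q_n$ for the right-hand side of \eqref{ren}. Testing \eqref{ren} with $\phi\Phi_n$ and using \eqref{Phi} and the notation \eqref{divcurl}, we get
\begin{align*}
\iint\phi b_n(p_n-\cR S_n)&=\iint\phi b_n\Big(\int p_n\,dx-\Delta^{-1}\div(g_nm_n)\Big)+u_n\cdot[\phi b_n,m_n]\\
&\quad+\iint\Phi_n\big(b_n(\partial_t\phi+u_n\cdot\grad\phi)+\phi q_n\big).
\end{align*}
By \eqref{lim} and \eqref{limb}, the same identity holds for the weak limits, with $g=0$.

The right-hand sides converge. Indeed, $g_nm_n\to0$ in $L^1(L^{\ell'})$ by Lemma \ref{L1}. Next, $\Phi_n\to\Phi$ in $C([0,T];L^{r'})$, and its cofactor converges weakly in $L^r(Q)$. By \eqref{ren}, $b_n\to\la b\ra$ in $C_w([0,T];L^k)$ for every $k<\infty$, which settles the term with $\int p_n\,dx$. It also implies that $[\phi b_n,m_n]$ converges weakly in $L^{\ell'}$ at every time, with a uniform bound. This sequence therefore converges strongly in $L^{r'}(W^{-1,r'})$, while $u_n\rightharpoonup u$ in $L^r(W^{1,r})$.

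Consequently, $\la b\,(p-\bar p)\ra$ is the weak limit of $b_n\cR(S_n-\bar S)$. Along a subsequence, $|\cR(S_n-\bar S)|^{r'}$ converges weakly to a finite measure. Let $\Xi\in L^1(Q)$ be the density of its absolutely continuous part. H\"older's inequality on small balls and Lebesgue's differentiation theorem give
\[
|\la b\,(p-\bar p)\ra|\le\la|b|^r\ra^{1/r}\,\Xi^{1/r'}\qquad\mbox{almost everywhere}.
\]
We let $b$ run through a countable family that is uniformly dense in $C_c([0,\infty))$. By duality, $\la|p-\bar p|^{r'}\ra\le\Xi$.
\end{proof}

The existence theorem follows from two applications of the proposition.

\begin{proof}[Proof of Theorem \ref{T1}]
We first fix $\kappa\in(0,\kappa_0]$ and let $\eps\to0$ in the solutions of Lemma \ref{L1}. By \eqref{b1}, the pressures are bounded in $L^{r'}(Q)\cap L^\infty(L^1)$. By interpolation, they are then bounded in $L^{k_1}(L^{k_2})$ for some $k_1>r'$ and $k_2>\ell'$. Since $v$ is bounded in $L^r(L^\ell)$, hypothesis \eqref{HA} holds, and \eqref{HB} follows from \eqref{fatou}. Proposition \ref{P1} yields a $(0,\kappa)$-solution $(\rho^\kappa,u^\kappa,S^\kappa)$. Along the approximating sequence, $\rho$, $p$ and $pv$ converge in $L^1(Q)$ to $\rho^\kappa$, $p^\kappa=p(\rho^\kappa)$ and $p^\kappa u^\kappa$, respectively.

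Now let $0<\kappa_n\to0$. By Lemma \ref{L7}, $p^{\kappa_n}$ is bounded in $L^\sigma(L^{r'})\subset L^\sigma(L^2)$. From
\[
p|u|\lesssim\big(1+p^{1-\frac1{2\gamma}}\big)\sqrt\rho|u|
\]
and \eqref{b1}, we see that $p^{\kappa_n}u^{\kappa_n}$ is bounded in $L^\sigma(L^k)$ for some $k>1$. Both sequences are thus equi-integrable. By the first step, we can select $(\eps_n,\kappa_n)$-solutions $(\rho_n,u_n,S_n)$ with $0<\eps_n\le\kappa_n$ and
\[
\|\rho_n-\rho^{\kappa_n}\|_{L^1(Q)}+\|p_n-p^{\kappa_n}\|_{L^1(Q)}+\|p_nv_n-p^{\kappa_n}u^{\kappa_n}\|_{L^1(Q)}\le\frac1n .
\]
They satisfy \eqref{HA}, because $\eps_n\|p_n\|_{L^{r'}(Q)}\lesssim\kappa_n^{1/r}$. Along a subsequence, $\rho_n$ and $\rho^{\kappa_n}$ generate the same Young measure, so that \eqref{HB} follows from Lemmas \ref{L7} and \ref{L8}. Proposition \ref{P1} now gives a $(0,0)$-solution, which is a weak solution of \eqref{NS}. Its pressure is the limit of $p^{\kappa_n}$ and therefore belongs to $L^\sigma(L^{r'})$.
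\end{proof}

\end{document}
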